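\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cs}{$C^*$-al\-ge\-bra}

\begin{document}

\title{Fixed points and the Kervaire--Laudenbach problem\\ over $C^*$-algebras}
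\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove a Brouwer fixed point theorem with coefficients in an
arbitrary unital \Cs{} $B$: every noncommutative continuous self-map of the
unit ball has a fixed point in some \Cs{} containing $B$. It follows that
every equation of exponent sum $\pm1$ with unitary coefficients in $B$ has a
unitary solution in such an algebra. If $B$ has a character, then the same
holds for every nonsingular system of equations. No finiteness or
approximation property of $B$ is needed. The statements conjectured for groups
by Kervaire--Laudenbach and by Howie are the special case of full group \Cs s.
\end{abstract}

\section{Introduction}

Let $g_0,\dots,g_k$ be unitaries in a unital \Cs{} $B$. This paper is about
the problem of solving
\begin{equation}\label{eq:intro}
g_0u^{e_1}g_1u^{e_2}\cdots u^{e_k}g_k=1
\end{equation}
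for a unitary $u$ in some \Cs{} containing $B$, when the exponent sum
$e_1+\dots+e_k$ is non-zero. A closely related problem is to solve $x=f(x)$,
where $f$ is a noncommutative continuous function of $x$ and $x^*$, with
coefficients in $B$, that sends contractions to contractions.

For a matrix algebra both problems are settled by topology, the second by
Brouwer's theorem and the first by the degree argument of Gerstenhaber and
Rothaus, \cite{GR}. Taking limits, one also covers subalgebras of
$\prod M_{n_i}/\bigoplus M_{n_i}$. These are stably finite, so nothing is
learned about the Cuntz algebras or about $\cB(H)$. Moreover, Brouwer's
theorem fails badly in infinite dimensions: the unit ball of any infinite
dimensional normed space has a Lipschitz self-map without even approximate
fixed points, \cite{LS}.

The first problem is the operator algebraic form of the Kervaire--Laudenbach
conjecture, which says that \eqref{eq:intro}, with coefficients in a group $G$,
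can be solved in a larger group. Howie's conjecture, \cite{How}, says the same
for nonsingular systems of equations. The published results cover locally
indicable groups, \cite{How}, torsion-free groups when the exponent sum is
$\pm1$, \cite{Kly}, and hyperlinear groups, \cite{Pes}; see also \cite{KT} and
\cite{NT}. To our recollection, proofs of both conjectures for all groups were
announced by OpenAI in 2026, \cite{OAI}. We have not been able to consult those
manuscripts, and we claim no priority for the statement about groups. The
problem for \Cs s asks for more, because the extension must respect every
linear relation and every norm inequality among the coefficients. We know of
no earlier general result on it beyond what finite dimensional approximation
gives.

Our approach has a parallel in the work of Blanchard, Rohde and R\o rdam, \cite{BRR},
on properly infinite $C(X)$-algebras. They reduce a question about all \Cs s
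to one about a universal free product, and they observe that local solutions
which cannot be patched as they stand can be patched after passing to a direct
sum, \cite[Proposition~2.7]{BRR}. We also work in a free product,
and we patch solutions to a continuous family of linear equations. On
one part of the parameter space the equation has a unique solution. Towards the
edge of that part the operator acquires an approximate kernel, and with extra
direct summands at our disposal we can use it to patch the solution to a field
of long vectors (Lemma~\ref{lm:patch}). An a priori bound then keeps a finite
dimensional degree argument away from the long vectors. Such use of a priori
bounds goes back to Leray, Schauder and Schaefer, cf.\ \cite{Sch}, and the use
of direct sums to mix quadratic data is familiar from control theory,
\cite{MT}.

We show that $x=f(x)$ can always be solved (Theorem~\ref{thm:brouwer}), and
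hence that \eqref{eq:intro} can be solved over every unital \Cs{} when the
exponent sum is $\pm1$ (Corollary~\ref{cor:kervaire}). In
Section~\ref{sec:nonsing} we solve all nonsingular systems over every \Cs{}
with a character (Theorem~\ref{thm:howie}). For groups this gives, besides
Howie's conjecture, control of the norms in any prescribed unitary
representation (Corollary~\ref{cor:groups}). We have not been able to remove
the character from Theorem~\ref{thm:howie}, see Section~\ref{sec:remarks}.

Section~\ref{sec:examples} contains two examples. The first shows that one has
to enlarge $B$. The second gives a short new proof of the recent result,
\cite{K1}, that properly infinite \Cs s need not be $K_1$-injective, which was
the question left open in \cite{BRR}.

\section{Patching solutions of linear equations}\label{sec:patch}

All \Cs s are non-zero and unital, and all inclusions, $^*$-homomorphisms and
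free products are unital. Free products are full. We let $\cU(A)$ be the
unitary group of $A$ and $\cU^0(A)$ the component of the unit. The standard
basis of $\ell^2$ is $e_0,e_1,e_2,\dots$.

The lemma below provides a continuous field of vectors, each of which is
either long or an approximate solution.

\begin{lemma}\label{lm:patch}
Let $Y$ be a compact Hausdorff space, let $K\neq0$ be a Hilbert space, and let
$y\mapsto A_y\in\cB(K)$ and $y\mapsto v_y\in K$ be norm continuous. For all
$R,\ep>0$ there is a continuous map $y\mapsto\xi_y\in K\otimes\ell^2$ such that
\begin{enumerate}
\item if $\|\xi_y\|\le R$, then $\|(A_y\otimes1)\xi_y-v_y\otimes e_0\|<\ep$;
\item if $A_y=1$ and $v_y=0$, then $\xi_y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
$$m(y)=\min\Big\{\inf_{\|\eta\|=1}\|A_y\eta\|,\ \inf_{\|\eta\|=1}\|A_y^*\eta\|\Big\}.$$
This function is continuous. It is positive precisely when $A_y$ is invertible,
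and then the two infima agree. Choose $0<\delta\le1/2$ with $3\delta R<\ep$,
and let $Y_0$ be the compact set where $\delta\le m\le2\delta$.

For each $y\in Y_0$ there is a unit vector $\eta$ with $\|A_y\eta\|<3\delta$.
Hence there are unit vectors $\eta_1,\dots,\eta_k$ such that the open sets
$V_j=\{y:\|A_y\eta_j\|<3\delta\}$ cover $Y_0$. Put $V_{k+1}=Y\setminus Y_0$,
let $\eta_{k+1}$ be any unit vector, and take a partition of unity $(f_j)$
subordinate to $V_1,\dots,V_{k+1}$. Then
$$\eta_y=\sum_{j=1}^{k+1}f_j(y)^{1/2}\,\eta_j\otimes e_j$$
is a continuous field of unit vectors, orthogonal to $K\otimes e_0$, and
$\|(A_y\otimes1)\eta_y\|<3\delta$ for $y\in Y_0$.

Take continuous functions $\varphi,\psi\colon[0,\infty)\to[0,1]$ such that
$\varphi=0$ on $[0,\delta/2]$, $\varphi=1$ on $[\delta,\infty)$, $\psi=1$ on
$[0,\delta]$, and $\psi=0$ on $[2\delta,\infty)$. Set
$$\xi_y=\varphi(m(y))\,A_y^{-1}v_y\otimes e_0+2R\,\psi(m(y))\,\eta_y,$$
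where the first term is read as $0$ when $m(y)=0$. This is continuous in $y$,
and (ii) holds because $2\delta\le1$.

Suppose that $\|\xi_y\|\le R$. The two terms are orthogonal, so
$\psi(m(y))\le1/2$. Thus $m(y)>\delta$ and $\varphi(m(y))=1$, whence
$$(A_y\otimes1)\xi_y-v_y\otimes e_0=2R\,\psi(m(y))\,(A_y\otimes1)\eta_y.$$
The right-hand side is zero if $m(y)\ge2\delta$. Otherwise $y\in Y_0$, and its
norm is at most $3\delta R<\ep$.
\end{proof}

Fix a Hilbert space $H_0$ and a unit vector $\Omega_0\in H_0$. Put
$H=H_0\otimes\ell^2$ and $\Omega=\Omega_0\otimes e_0$, and let $b\in\cB(H_0)$
act on $H$ as $b\otimes1$. We regard a tuple $\alpha\in H^r$ as an operator
$\C^r\to H$, with operator norm $\|\alpha\|$ and Hilbert space norm
$\|\alpha\|_2\ge\|\alpha\|$. Write
$\widetilde\alpha=(\Omega,\alpha)\in H^{r+1}$. For a finite set
$F\subseteq\cB(H_0)$ containing $1$ put
$$\mu_F(\alpha)=(\widetilde\alpha^*b\,\widetilde\alpha)_{b\in F}\in E_F,
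\qquad\text{where}\quad E_F=\bigoplus_{b\in F}M_{r+1}(\C).$$
Thus $\mu_F(\alpha)$ is a finite list of inner products.

\begin{definition}
Let $Z$ be a compact metric space. A \emph{moment function} on $H^r\times Z$ is
a function of the form $k(\mu_F(\alpha),\zeta)$, where $F$ is as above and $k$
is a continuous function from $E_F\times Z$ to scalar matrices of some fixed
size. A map $T\colon H^r\times Z\to H^n$ is of \emph{finite type} if
\begin{equation}\label{eq:type}
T(\alpha,\zeta)=\sum_{b\in F}b\,\widetilde\alpha\,k_b(\mu_F(\alpha),\zeta)
\end{equation}
for some $F$ and some continuous functions
$k_b\colon E_F\times Z\to M_{r+1,n}(\C)$.
\end{definition}

\begin{remark}\label{rem:closure}
The set $F$ can always be enlarged. Hence the maps of finite type are closed
under sums, under concatenation of tuples, under left multiplication by
elements of $\cB(H_0)$, and under right multiplication by moment functions. If
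$S$ and $T$ are of finite type, then $S^*T$ is a moment function. A continuous
function of moment functions is again a moment function. By Tietze's theorem it
need only be defined on a closed set containing their values, such as the
positive matrices.
\end{remark}

\begin{proposition}\label{prop:vectors}
Let $Z$ be a closed, connected, oriented manifold, possibly a point, and let
$z\in Z$. Let $T\colon H^r\times Z\to H^r$ be a bounded map of finite type, and
let $w\colon E_F\times Z\to Z$ be a continuous map such that $w(0,\cdot)$ has
non-zero degree. Then for each $\ep>0$ there are $\alpha\in H^r$ and
$\zeta\in Z$ with
$$\|T(\alpha,\zeta)-\alpha\|_2<\ep,\qquad w(\mu_F(\alpha),\zeta)=z.$$
\end{proposition}

\begin{proof}
We may assume that $\ep<1$ and that \eqref{eq:type} holds with the same $F$.
Write $\mu=\mu_F$ and $E=E_F$. Let $k_b''$ be the top row of $k_b$ and let
$k_b'$ consist of the remaining rows, so that
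$\widetilde\alpha k_b=\alpha k_b'+\Omega k_b''$. Choose $R$ with
$\|T(\alpha,\zeta)\|_2\le R$ for all $\alpha$ and $\zeta$.

As $1\in F$, there is a real linear functional $N$ on $E$ with
$N(\mu(\alpha))=\|\alpha\|_2^2$ for all $\alpha$. Take a continuous function
$\lambda\colon E\to[0,1]$ which is $1$ where $N\le(R+1)^2$ and $0$ where
$N\ge(R+2)^2$. Let $\Theta\subseteq E$ be a closed Euclidean ball about $0$
whose interior contains the bounded set $\{\mu(\alpha):\|\alpha\|_2\le R+2\}$.

For $y=(\theta,\zeta)\in\Theta\times Z$ define an operator $A_y$ on $K=H_0^r$
and a vector $v_y\in K$ by
$$A_y\beta=\beta-\lambda(\theta)\sum_{b\in F}b\,\beta\,k_b'(y),\qquad
v_y=\lambda(\theta)\sum_{b\in F}b\,\Omega_0\,k_b''(y).$$
Identify $K\otimes\ell^2$ with $H^r$, and let $y\mapsto\xi_y\in H^r$ be given
by Lemma~\ref{lm:patch} for the constants $R+2$ and $\ep$. Let $\bar\xi_y$ be
the radial retraction of $\xi_y$ onto the ball $\|\cdot\|_2\le R+2$, and put
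$\Phi(y)=\mu(\bar\xi_y)$. Then $\Phi$ maps $\Theta\times Z$ continuously into
the interior of $\Theta$.

Consider the homotopy
$$\Psi_t\colon\Theta\times Z\to E\times Z,\qquad
\Psi_t(\theta,\zeta)=\big(\theta-t\,\Phi(\theta,\zeta),\,w(t\theta,\zeta)\big),
\qquad t\in[0,1].$$
No point of $\partial\Theta\times Z$ is mapped to $(0,z)$, so the degree of
$\Psi_t$ at $(0,z)$ is independent of $t$. For $t=0$ it is the degree of
$w(0,\cdot)$, which is non-zero. Hence there is $y=(\theta,\zeta)$ with
$\theta=\Phi(y)$ and $w(\theta,\zeta)=z$. Put $\alpha=\xi_y$.

If $\|\alpha\|_2\ge R+2$, then $N(\theta)=(R+2)^2$ and $\lambda(\theta)=0$.
This gives $A_y=1$ and $v_y=0$, so $\alpha=0$ by Lemma~\ref{lm:patch}~(ii), a
contradiction. Therefore $\|\alpha\|_2<R+2$ and $\theta=\mu(\alpha)$.
Lemma~\ref{lm:patch}~(i) now reads
$$\|\alpha-\lambda(\theta)T(\alpha,\zeta)\|_2<\ep.$$
It follows that $\|\alpha\|_2<R+1$, so $\lambda(\theta)=1$, and we are done.
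\end{proof}

\section{Fixed points in free products}\label{sec:brouwer}

Let $B\langle x_1,\dots,x_n\rangle$ be the universal \Cs{} generated by a copy
of $B$ and contractions $x_1,\dots,x_n$. If $C$ contains $B$ and
$c=(c_1,\dots,c_n)$ is a tuple of contractions in $C$, then there is a unique
$^*$-homomorphism $B\langle x_1,\dots,x_n\rangle\to C$ which is the identity on
$B$ and sends $x_j$ to $c_j$. We denote the image of $f$ by $f(c)$. In this way
the elements of $B\langle x_1,\dots,x_n\rangle$ are the noncommutative
continuous functions with coefficients in $B$.

To solve equations in an extension of $B$, it is enough to solve them
approximately on finitely many vectors:

\begin{lemma}\label{lm:criterion}
Let $B\subseteq D$ be \Cs s, with $B$ faithfully represented on $H_0$. Let
$\cR\subseteq D$ be finite, and let $\cW\subseteq D$ have dense linear span.
Suppose that for every unit vector $\Omega_0\in H_0$, every finite set
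$\cW_0\subseteq\cW$ and every $\ep>0$ there are a representation $\rho$ of $D$
and a unit vector $\Omega$ such that
$$\|\rho(b)\Omega\|=\|b\,\Omega_0\|\quad(b\in B),\qquad
\|\rho(qa)\Omega\|<\ep\quad(q\in\cR,\ a\in\cW_0).$$
If $I$ is the closed two-sided ideal generated by $\cR$, then $B\to D/I$ is
injective.
\end{lemma}

\begin{proof}
The finite sums $d=\sum_id_iq_ia_i$, with $d_i\in D$, $q_i\in\cR$ and
$a_i\in\cW$, are dense in $I$. For such a $d$ and for $b\in B$ the hypothesis
gives
$$\|b+d\|\ge\|\rho(b+d)\Omega\|\ge\|b\,\Omega_0\|-\ep\sum_i\|d_i\|.$$
As $\ep$ and $\Omega_0$ are arbitrary, $\|b+d\|\ge\|b\|$.
\end{proof}

\begin{theorem}\label{thm:brouwer}
Let $B$ be a unital \Cs, and let $f_1,\dots,f_n$ be contractions in
$B\langle x_1,\dots,x_n\rangle$. Then there are a \Cs{} $C$ containing $B$ and
a tuple $c=(c_1,\dots,c_n)$ of contractions in $C$ such that $f_j(c)=c_j$ for
all $j$.
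\end{theorem}

\begin{proof}
Represent $B$ faithfully on $H_0$. We verify the hypothesis of
Lemma~\ref{lm:criterion} for $D=B\langle x_1,\dots,x_n\rangle$ and
$\cR=\{x_j-f_j\}$, with $\cW$ the set of products of contractions from $B$ and
the elements $x_j,x_j^*$. We can then take $C=D/I$.

Let $\Omega_0$, elements $a_1,\dots,a_k\in\cW$ and $\ep>0$ be given, and let
$H$ and $\Omega$ be as in Section~\ref{sec:patch}. Choose $p_j$ in the linear
span of $\cW$ with $\|p_j\|\le1$ and $\|p_j-f_j\|<\ep$. Put $r=(n+1)k$, and
write $\alpha\in H^r$ as $(\beta,\gamma_1,\dots,\gamma_n)$ with
$\beta,\gamma_j\in H^k$.

Let $g(t)=\min\{1,t^{-1/2}\}$. For any operator $y$ the operator $yg(y^*y)$ is
a contraction, and
\begin{equation}\label{eq:clip}
\|yg(y^*y)-y\|=\max\{0,\|y\|-1\}.
\end{equation}
Define finite rank contractions $c_j=c_j(\alpha)$ on $H$ by
$$c_j=y_j\,g(y_j^*y_j),\qquad y_j=\gamma_j\beta^*.$$
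Write $g(t)=1+tg_1(t)$ with $g_1$ continuous on $[0,\infty)$, and put
$G=\beta^*\beta$ and $Q_j=(\gamma_j^*\gamma_j)^{1/2}$. Then
$y_j^*y_j=(\beta Q_j)(\beta Q_j)^*$. From the identity
$g(vv^*)=1+vg_1(v^*v)v^*$ we get
$$c_j=\gamma_j\big(1+GQ_j\,g_1(Q_jGQ_j)\,Q_j\big)\beta^*.$$
The middle factor is a moment function. By Remark~\ref{rem:closure}, applying
$c_j$ or $c_j^*$ to a map of finite type therefore gives a map of finite type.
Consequently $T(\alpha)=(\beta',\gamma_1',\dots,\gamma_n')$, where
$$\beta'=\big(a_1(c)\Omega,\dots,a_k(c)\Omega\big),\qquad
\gamma_j'=p_j(c)\,\beta\,(G+\ep^2)^{-1},$$
is of finite type. It is bounded, since $\|\beta'\|\le\sqrt k$ and
$\|\beta(G+\ep^2)^{-1}\|\le1/(2\ep)$.

Put $L=\sqrt k+1$, and choose $0<\eta\le1$ with $2\eta(L^2+1)<\ep/2$.
Proposition~\ref{prop:vectors}, with $Z$ a point, gives $\alpha$ with
$\|T(\alpha)-\alpha\|_2<\eta$. In particular $\|\beta\|\le L$. The operator
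$P=\beta(G+\ep^2)^{-1}\beta^*$ is a contraction, and
$$\|\beta-P\beta\|=\ep^2\,\|\beta(G+\ep^2)^{-1}\|\le\ep/2.$$
We have $\|y_j-p_j(c)P\|=\|(\gamma_j-\gamma_j')\beta^*\|\le\eta L$. Hence
$\|y_j\|\le1+\eta L$, and \eqref{eq:clip} yields
$\|c_j-p_j(c)P\|\le2\eta L$. It follows that
$$\|(c_j-p_j(c))\beta'\|\le\|(c_j-p_j(c))\beta\|+2\eta
\le2\eta L^2+\ep/2+2\eta<\ep.$$
Thus $\|(c_j-f_j(c))a_i(c)\Omega\|<2\ep$ for all $i$ and $j$. The
representation $\rho(f)=f(c)$ of $D$ on $H$ is as required, with $2\ep$ in
place of $\ep$.
\end{proof}

Let $\F_n$ be the free group on $u_1,\dots,u_n$. A \emph{system of equations
over $B$} is a finite list of words $w_1,\dots,w_m\in\cU(B)*\F_n$. It is
\emph{solvable} if there are a \Cs{} $C$ containing $B$ and unitaries in $C$
which, when substituted for $u_1,\dots,u_n$, make every $w_j$ equal to $1$. The
\emph{content} of a word is the element of $\F_n$ obtained by deleting its
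coefficients.

\begin{corollary}\label{cor:kervaire}
Let $B$ be any unital \Cs. A system of equations over $B$ is solvable if its
contents form part of a basis of $\F_n$. In particular, \eqref{eq:intro} is
solvable whenever $e_1+\dots+e_k=\pm1$.
\end{corollary}

\begin{proof}
After changing the basis and adding equations $u_j=1$, we may assume that $m=n$
and that $w_j$ has content $u_j$. We may also enlarge $B$ to $\cB(H_0)$, whose
unitary group is connected. Then $w_j$ is homotopic to $u_j$ in the unitary
group of $D=B*C^*(\F_n)$. Hence
$$w_j=u_j\exp(ih_{j1})\cdots\exp(ih_{jk})$$
for some $k$ and some self-adjoint contractions $h_{jl}\in D$.

Let $D'$ be the universal \Cs{} generated by $B$ and contractions $x_{jl}$. Let
$\sigma\colon D\to D'$ be the $^*$-homomorphism which fixes $B$ and satisfies
$$\sigma(u_j)=\exp(-i\operatorname{Re}x_{jk})\cdots\exp(-i\operatorname{Re}x_{j1}).$$
Theorem~\ref{thm:brouwer} gives contractions $c_{jl}$ in an extension of $B$
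with $c_{jl}=\sigma(h_{jl})(c)$. These are self-adjoint, so
$$\sigma(w_j)(c)=\exp(-ic_{jk})\cdots\exp(-ic_{j1})\,
\exp(ic_{j1})\cdots\exp(ic_{jk})=1.$$
The unitaries $\sigma(u_j)(c)$ thus solve the system.
\end{proof}

\section{Two examples}\label{sec:examples}

The first example is an operator version of Kakutani's fixed point free map of
the Hilbert ball, \cite{Kak}.

\begin{example}\label{ex:kakutani}
Let $B=\cB(\ell^2)$, and let $s_1,s_2\in B$ be isometries with orthogonal
ranges such that $\bigcap_ks_2^k\ell^2=0$. The element
$$f=s_1(1-x^*x)^{1/2}+s_2x\in B\langle x\rangle$$
is an isometry. A fixed point $c$ is therefore an isometry with $c=s_2c$, and
there is no such element in $B$. So one cannot take $C=B$ in
Theorem~\ref{thm:brouwer}.
\end{example}

In contrast with the Lipschitz maps of \cite{LS}, however, approximate fixed
points can be found on the original Hilbert space, provided that the
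coefficients generate no compact operators.

\begin{proposition}
Let $H$ be a separable Hilbert space, and let $B\subseteq\cB(H)$ be a separable
\Cs{} containing no non-zero compact operator. For every contraction
$f\in B\langle x\rangle$ there are contractions $c_k\in\cB(H)$ with
$\|f(c_k)-c_k\|\to0$.
\end{proposition}

\begin{proof}
Let $c\in C$ be a fixed point of $f$. We may assume that $C$ is separable. Let
$\pi$ be a faithful representation of $C$, of infinite multiplicity, on a
separable Hilbert space. By Voiculescu's theorem, \cite{Voi}, two faithful
unital representations of a separable \Cs{} on separable Hilbert spaces are
approximately unitarily equivalent if their images contain no non-zero compact
operators. So there are unitaries $V_k$ with $V_k\pi(b)V_k^*\to b$ in norm for
all $b\in B$. Put $c_k=V_k\pi(c)V_k^*$. Then
$\|p(c_k)-V_k\pi(p(c))V_k^*\|\to0$ for every $^*$-polynomial $p$, and hence for
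every $p\in B\langle x\rangle$. Now take $p=f$.
\end{proof}

\begin{example}\label{ex:cuntz}
Let $s_1,s_2,\dots$ be the canonical generators of $\cO_\infty$, and let $u$ be
the canonical generator of $C(\T)$. Put
$$D=\cO_\infty\langle x\rangle,\qquad Q=\cO_\infty*C(\T).$$
Both algebras are properly infinite, and $x\mapsto u$ defines a surjection
$D\to Q$.
\end{example}

Recall that $A$ is \emph{$K_1$-injective} if $\cU(A)/\cU^0(A)\to K_1(A)$ is
injective. It has \emph{real rank less than $n$} if every $n$-tuple of
self-adjoint elements is a limit of self-adjoint tuples $(y_j)$ with
$\sum y_j^2$ invertible. The existence of properly infinite \Cs s that are not
$K_1$-injective is due to \cite{K1}.

\begin{proposition}
In the notation of Example~\ref{ex:cuntz}:
\begin{enumerate}
\item $Q$ is not $K_1$-injective.
\item $D$ has infinite real rank.
\end{enumerate}
\end{proposition}

\begin{proof}
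(i). Put $v=us_1s_1^*$. This is a partial isometry for which $1-v^*v$ and
$1-vv^*$ are properly infinite and full. By \cite[Lemma~2.4~(i)]{BRR} such a
partial isometry extends to a unitary with trivial $K_1$-class. So there is
$z\in\cU(Q)$ with $[z]=0$ and $zs_1=us_1$.

Suppose that $z\in\cU^0(Q)$. Then $z$ lifts to a unitary $\widetilde z\in D$,
and Theorem~\ref{thm:brouwer} gives $c$ with $c=-\widetilde z(c)$. As $c$ is
unitary, evaluation at $c$ factors through $Q$. Hence
$cs_1=\widetilde z(c)s_1=-cs_1$, which is impossible because $cs_1$ is an
isometry.

(ii). Put $h_j=\operatorname{Re}(s_j^*xs_j)$ for $j=1,\dots,n$, and let
$y_j\in D$ be self-adjoint with $\|h_j-y_j\|\le1$. Then
$f=\sum_js_j(h_j-y_j)s_j^*$ is a contraction. At a fixed point $c$ of $f$ we
have
$$h_j(c)=\operatorname{Re}(s_j^*f(c)s_j)=h_j(c)-y_j(c).$$
Thus $y_j(c)=0$ for all $j$, and $\sum y_j^2$ is not invertible.
\end{proof}

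\section{Nonsingular systems of equations}\label{sec:nonsing}

The \emph{exponent matrix} of a system $w_1,\dots,w_m$ is the $m\times n$
matrix whose $(j,l)$ entry is the exponent sum of $u_l$ in $w_j$. The system is
\emph{nonsingular} if this matrix has rank $m$. We shall combine
Proposition~\ref{prop:vectors} with the following result from \cite{GR}.

\begin{proposition}[Gerstenhaber--Rothaus]\label{prop:GR}
If $n$ elements of $\F_n$ have exponent matrix $M$, then the word map
$U(r)^n\to U(r)^n$ that they define has degree $(\det M)^r$.
\end{proposition}

We also need a way to compress unitaries to finite dimensions. For a
self-adjoint operator $h$, let $\kappa(h)=(1+ih)(1-ih)^{-1}$ be its Cayley
transform.

\begin{lemma}\label{lm:cayley}
Let $h$ be a self-adjoint contraction on a Hilbert space $L$, let
$J\colon\C^r\to L$ be an isometry, and put $P=JJ^*$, $g=\kappa(h)$ and
$\widehat g=\kappa(J^*hJ)$. Then
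$$\|J^*gv-\widehat gJ^*v\|\le\|(1-P)v\|+\|(1-P)gv\|,\qquad v\in L.$$
\end{lemma}

\begin{proof}
Put $\widehat h=J^*hJ$, so that $J^*h=\widehat hJ^*+J^*h(1-P)$. Applying $J^*$
to the identity $(1-ih)gv=(1+ih)v$ gives
$$(1-i\widehat h)(J^*gv-\widehat gJ^*v)=iJ^*h(1-P)(v+gv).$$
The claim follows because $\|(1-i\widehat h)^{-1}\|\le1$.
\end{proof}

\begin{theorem}\label{thm:howie}
Let $B$ be a unital \Cs{} which has a character. Then every nonsingular system
of equations over $B$ is solvable.
\end{theorem}

\begin{proof}
By adding equations of the form $u_l=1$ we may assume that the system is
$w_1,\dots,w_n$ and that its exponent matrix has non-zero determinant.
Represent $B$ faithfully on $H_0$, and let $\chi$ be a character of $B$. We
verify the hypothesis of Lemma~\ref{lm:criterion} for $D=B*C^*(\F_n)$ and
$\cR=\{w_j-1\}$, with $\cW$ the image of $\cU(B)*\F_n$ in $D$. Fix $\Omega_0$
and a finite set $\cW_0$ of words, and let $H$ and $\Omega$ be as in
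Section~\ref{sec:patch}.

Embed $B$ into $\cB(H_0)\oplus\C$ by $b\mapsto(b,\chi(b))$. By the Borel
functional calculus, each unitary in $\cB(H_0)\oplus\C$ has the form
$\kappa(h)^2$ for a self-adjoint contraction $h$. We can therefore write the
words $w_j$ and $a\in\cW_0$ as strings in the letters $u_l^{\pm1}$ and finitely
many \emph{coefficient letters}
$$g=(g',g'')=\kappa(h),\qquad h=(h',h'')\in\cB(H_0)\oplus\C,\quad
h=h^*,\quad\|h\|\le1.$$
Let $S$ be the set of all terminal segments, the empty one included, of the
strings $w_ja$ with $1\le j\le n$ and $a\in\cW_0$. Let $\ell$ be the greatest
length of a string in $S$, put $r=|S|$, and index the standard basis $(e_s)$ of
$\C^r$ by $S$. Let $\cB(H_0)\oplus\C$ act diagonally on $L=H\oplus\C^r$. Note
that $\ell$ does not depend on the number $\delta>0$ which we now fix.

For $\alpha=(\alpha_s)_{s\in S}\in H^r$ define an isometry $J\colon\C^r\to L$
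by
$$J=\begin{pmatrix}\alpha\\ \delta1\end{pmatrix}(\alpha^*\alpha+\delta^2)^{-1/2},$$
and put $P=JJ^*$. The range of $J$ contains the vectors
$(\alpha_s,\delta e_s)$. For each coefficient letter $g=\kappa(h)$ we have
$$J^*hJ=(\alpha^*\alpha+\delta^2)^{-1/2}\,(\alpha^*h'\alpha+\delta^2h'')\,
(\alpha^*\alpha+\delta^2)^{-1/2}.$$
Hence, for a suitable $F$, we can write $J^*hJ=\widehat h(\mu_F(\alpha))$ with
$\widehat h$ a continuous function from $E_F$ to the self-adjoint $r\times r$
matrices.

Put $Z=U(r)^n$. For $(\theta,\zeta)\in E_F\times Z$ and a string $s$, let
$\widehat s\in U(r)$ be the result of substituting $\zeta_l$ for $u_l$ and
$\kappa(\widehat h(\theta))$ for each coefficient letter $\kappa(h)$. Set
$$w(\theta,\zeta)=(\widehat w_1,\dots,\widehat w_n)\in Z.$$
Replacing each $\widehat h$ by $t\widehat h$, $t\in[0,1]$, deforms $w(0,\cdot)$
into the word map of the contents. So $w(0,\cdot)$ has non-zero degree by
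Proposition~\ref{prop:GR}.

For $(\alpha,\zeta)\in H^r\times Z$ define unitaries on $L$ by
$$U_l=J\zeta_lJ^*+(1-P).$$
Let each string $s$ act on $L$, with $u_l$ acting as $U_l$, and write
$$v_s=s\,(\Omega,0)=(\xi_s,d_s)\in H\oplus\C^r.$$
For $v=(\xi,d)\in L$ we have
$$gv=(g'\xi,g''d),\qquad U_l^{\pm1}v=v+J(\zeta_l^{\pm1}-1)J^*v,\qquad
J^*v=(\alpha^*\alpha+\delta^2)^{-1/2}(\alpha^*\xi+\delta d).$$
Remark~\ref{rem:closure} and induction on the length of $s$ show that $\xi_s$
is of finite type and that $d_s$ is a moment function. Thus
$T(\alpha,\zeta)=(\xi_s)_{s\in S}$ is of finite type, and it is bounded because
$\|\xi_s\|\le1$. Proposition~\ref{prop:vectors} gives $\alpha$ and $\zeta$ such
that, with $\theta=\mu_F(\alpha)$,
\begin{equation}\label{eq:solution}
\|\xi_s-\alpha_s\|<\delta\quad(s\in S),\qquad
\widehat w_1=\dots=\widehat w_n=1.
\end{equation}

We claim that every $v_s$ is close to the range of $J$. Put
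$\nu(s)=\|(1-P)v_s\|$. By \eqref{eq:solution}, $(\xi_s,0)$ lies within
$2\delta$ of $(\alpha_s,\delta e_s)$, so
$$\|(1-P)(\xi_s,0)\|\le2\delta,\qquad s\in S.$$
In particular $\nu(\emptyset)\le2\delta$. As $U_l$ commutes with $P$, we have
$\nu(u_l^{\pm1}s)=\nu(s)$. If $g$ is a coefficient letter and $gs\in S$, then
\begin{equation}\label{eq:scalar}
v_{gs}=(\xi_{gs},0)+g''\big(v_s-(\xi_s,0)\big),
\end{equation}
and $g''$ is a scalar of modulus one. Hence $\nu(gs)\le\nu(s)+4\delta$. We
conclude that
$$\nu(s)\le\eta:=(4\ell+2)\delta,\qquad s\in S.$$

Now $J^*U_l^{\pm1}=\zeta_l^{\pm1}J^*$, and Lemma~\ref{lm:cayley} gives
$\|J^*v_{gs}-\widehat gJ^*v_s\|\le2\eta$ whenever $gs\in S$. By induction,
$$\|J^*v_s-\widehat s\,J^*v_\emptyset\|\le2\ell\eta,\qquad s\in S.$$
Apply this to $s=a$ and to $s=w_ja$, where $a\in\cW_0$. Since $\widehat w_j=1$,
we get $\|J^*(v_{w_ja}-v_a)\|\le4\ell\eta$, and so
$$\|v_{w_ja}-v_a\|\le(4\ell+2)\eta=(4\ell+2)^2\delta.$$

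Let $\rho$ be the representation of $D$ on $L$ with
$\rho(b)=(b\otimes1)\oplus\chi(b)1$ and $\rho(u_l)=U_l$. We have shown that
$$\|\rho(b)(\Omega,0)\|=\|b\,\Omega_0\|,\qquad
\|\rho((w_j-1)a)(\Omega,0)\|\le(4\ell+2)^2\delta.$$
As $\delta$ is arbitrary, Lemma~\ref{lm:criterion} applies. The images of
$u_1,\dots,u_n$ in $D/I$ solve the system.
\end{proof}

\begin{corollary}\label{cor:groups}
Let $G$ be a group, let $w_1,\dots,w_m\in G*\F_n$ be a nonsingular system, and
let $G_w$ be the quotient of $G*\F_n$ by the normal closure of these words.
\begin{enumerate}
\item For every unitary representation $\pi$ of $G$ there is a unitary
representation $\sigma$ of $G_w$ such that
$$\|\sigma(a)\|=\|(\pi\oplus1)(a)\|,\qquad a\in\C[G],$$
where $1$ is the trivial representation. If the contents form part of a basis
of $\F_n$, then one can replace $\pi\oplus1$ by $\pi$.
\item The natural map $G\to G_w$ is injective.
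\end{enumerate}
\end{corollary}

\begin{proof}
(i). Apply Theorem~\ref{thm:howie} to the \Cs{} generated by $(\pi\oplus1)(G)$,
which has a character, and represent the resulting extension faithfully. For
the second claim, apply Corollary~\ref{cor:kervaire} to the \Cs{} generated by
$\pi(G)$.

(ii). Take $\pi$ in (i) to be the regular representation.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Some condition on the exponents is needed in our results, since $ugu^{-1}=g'$
has no solution when $g$ and $g'$ have different spectra.

The character in Theorem~\ref{thm:howie} serves only to let $B$ act by scalars
on the auxiliary summand $\C^r$, as is used in \eqref{eq:scalar}. It comes for
free when $B$ is a full group \Cs{} or the unitization of a non-unital \Cs. For
an arbitrary unital $B$, the theorem solves every nonsingular system over
$B\oplus\C$, with each coefficient $g$ replaced by $(g,1)$. The solution need
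not commute with the projection $(1,0)$, however, so it cannot simply be cut
down. Corollary~\ref{cor:kervaire} needs no character, but it does not reach
other exponent sums, and we leave the remaining case open:

\begin{question}
Is every nonsingular system of equations solvable over every unital \Cs? In
particular, is every equation of exponent sum $2$ solvable over $\cO_2$?
\end{question}

The unknowns in our approximate solutions are finite rank operators, or finite
rank perturbations of the identity, and the vector states that we use are in
general not tracial. The following question therefore seems to need a further
idea.

\begin{question}
Given a tracial state on $B$, can the algebra $C$ in Theorem~\ref{thm:brouwer}
be chosen so that this state extends to a tracial state on $C$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BRR} E.~Blanchard, R.~Rohde and M.~R\o rdam, \emph{Properly infinite
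$C(X)$-algebras and $K_1$-injectivity}, J. Noncommut. Geom. \textbf{2} (2008),
263--282.

\bibitem{GR} M.~Gerstenhaber and O.~S.~Rothaus, \emph{The solution of sets of
equations in groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{48} (1962),
1531--1533.

\bibitem{How} J.~Howie, \emph{On pairs of $2$-complexes and systems of
equations over groups}, J. Reine Angew. Math. \textbf{324} (1981), 165--174.

\bibitem{Kak} S.~Kakutani, \emph{Topological properties of the unit sphere of a
Hilbert space}, Proc. Imp. Acad. Tokyo \textbf{19} (1943), 269--271.

\bibitem{Kly} A.~A.~Klyachko, \emph{A funny property of sphere and equations
over groups}, Comm. Algebra \textbf{21} (1993), 2555--2575.

\bibitem{KT} A.~Klyachko and A.~Thom, \emph{New topological methods to solve
equations over groups}, Algebr. Geom. Topol. \textbf{17} (2017), 331--353.

\bibitem{LS} P.~K.~Lin and Y.~Sternfeld, \emph{Convex sets with the Lipschitz
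fixed point property are compact}, Proc. Amer. Math. Soc. \textbf{93} (1985),
633--639.

\bibitem{MT} A.~Megretski and S.~Treil, \emph{Power distribution inequalities
in optimization and robustness of uncertain systems}, J. Math. Systems Estim.
Control \textbf{3} (1993), 301--319.

\bibitem{NT} M.~Nitsche and A.~Thom, \emph{Universal solvability of group
equations}, J. Group Theory \textbf{25} (2022), 1--10.

\bibitem{OAI} OpenAI, preprints on the Kervaire and Howie conjectures,
\texttt{github.com/openai/math}, 2026 (cited from memory).

\bibitem{Pes} V.~G.~Pestov, \emph{Hyperlinear and sofic groups: a brief guide},
Bull. Symbolic Logic \textbf{14} (2008), 449--480.

\bibitem{K1} \emph{Proper infiniteness does not imply $K_1$-injectivity},
preprint, arXiv:2612.11305, 2026.

\bibitem{Sch} H.~Schaefer, \emph{\"Uber die Methode der a priori-Schranken},
Math. Ann. \textbf{129} (1955), 415--416.

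\bibitem{Voi} D.~Voiculescu, \emph{A non-commutative Weyl--von Neumann
theorem}, Rev. Roumaine Math. Pures Appl. \textbf{21} (1976), 97--113.

\end{thebibliography}

\end{document}
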